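# Finitely many Dehn surgeries determine every knot

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a universal constant $N$ such that two distinct knots in $S^3$ have the same $r$-surgery for at most $N$ slopes $r$ not of the form $1/n$. Thus one fixed finite list of surgeries determines every knot, which disproves a conjecture of Kegel and Piccirillo. The exception is necessary: every finite set of slopes $1/n$ is shared by two distinct knots. We also give a universal bound on the number of common Dehn fillings of two distinct one-cusped hyperbolic manifolds.

## 1. Introduction

Knots are unoriented and considered up to isotopy. Write $K(r)$ for $r$-surgery on $K\subset S^3$. Two knots *share* $r\in\mathbb Q$ if their $r$-surgeries are orientation-preservingly homeomorphic.

**Previous results.** Building on Lackenby [La] and McCoy [Mc], Sorya [So] proved that $K(p/q)$ determines $K$ once $|q|$ exceeds a constant depending on $K$. This dependence cannot be removed: Hayden, Piccirillo and Wakelin [HPW] showed that every slope is shared by two distinct knots.

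It is folklore that distinct knots share only finitely many slopes. The known quantitative statements, for knots and for hyperbolic manifolds, depend on the pair [BKM, FPS2]. Kegel and Piccirillo [KP] found distinct knots sharing four integer slopes. They conjectured that distinct knots can share arbitrarily many integer slopes, and asked whether every finite set of slopes is shared by some pair.

**New results.** The conjecture is false, and the answer to the question is no.

**Theorem A.** *There is a universal constant $N$ such that two distinct knots share at most $N$ slopes not of the form $1/n$, $n\in\mathbb Z$. If one of them has no companion torus of winding number zero, for example if it is hyperbolic, then they share at most $N$ slopes in all.*

In particular, $K\mapsto (K(2),K(3),\dots,K(N+2))$ is injective on the set of all knots. The excluded slopes behave in the opposite way.

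**Theorem B.** *For every finite set of slopes of the form $1/n$, there are two distinct knots that share all of them.*

The hyperbolic case of Theorem A does not need $S^3$. Hyperbolic manifolds are orientable and of finite volume throughout.

**Theorem C.** *There is a universal constant $N'$ with the following property. Let $Y,Y'$ be hyperbolic 3-manifolds, each with a chosen cusp. Let $r_1,\dots,r_n$ be distinct slopes on the first cusp and $r'_1,\dots,r'_n$ distinct slopes on the second. Let $f_j:Y(r_j)\to Y'(r_j')$ be homeomorphisms. Then all but at most $N'$ of the $f_j$ restrict, after isotopy, to a homeomorphism $Y\to Y'$ taking $r_j$ to $r'_j$.*

So two non-homeomorphic one-cusped hyperbolic manifolds have at most $N'$ common fillings.

The classical argument recognizes the core of a long filling as the shortest geodesic. Its constants therefore depend on the systole, as in [FPS1, Theorems 7.29–7.30]. We instead drill out all geodesics shorter than a threshold that none of them crosses during the fillings. Such a threshold exists by the next theorem. Recall that the *normalized length* of a slope is its length on a cusp torus rescaled to area one.

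**Theorem D.** *There are universal $\epsilon_1,L_1,C>0$ with the following property. Let $\gamma_1,\dots,\gamma_k$ be the primitive closed geodesics shorter than $\epsilon_1$ in a hyperbolic 3-manifold $Y$. Let $r$ be a slope of normalized length $L\ge L_1$, and let $\Sigma\subset Y(r)$ be the core of the filling. Then $Y(r)$ is hyperbolic, and $\Sigma\cup\gamma_1\cup\dots\cup\gamma_k$ is isotopic to a geodesic link containing every closed geodesic shorter than $\epsilon_1/2$. Moreover $\ell(\Sigma)\le C/L^2$, and*
$$\sum_{i=1}^k\left|\log\frac{\ell_{Y(r)}(\gamma_i)}{\ell_Y(\gamma_i)}\right|\le \frac{C}{L^2}.$$

Bounds on each single term are known [Bro, FPS1]. What is new is a bound on the sum that is independent of $k$.

After drilling, the $f_j$ generate a finite group that permutes cusps, and Section 3 shows that this is impossible if too many $f_j$ move the core. That step uses the classification of finite simple groups. We do not compute the constants.

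## 2. Proof of Theorem D

### 2.1. The cone deformation

We quote the following from Hodgson–Kerckhoff [HK, §§2, 4, 5] and Futer–Purcell–Schleimer [FPS1, §§4–5, 8–9]. The latter allows further cusps. Fix $a\in(0,1/2]$ and a small $\epsilon_1>0$. The statements hold once $L$ is large in terms of $a$ and $\epsilon_1$.

**(H1)** There is a family $g_t$, $0\le t\le 4\pi^2$, of hyperbolic metrics on $Y$, with $g_0$ complete. For $t>0$ the completion $M_t$ is a finite-volume cone structure on $Y(r)$ with angle $\sqrt t$ along $\Sigma$. In the smooth manifold $M_{4\pi^2}$ we have $\ell(\Sigma)\le C/L^2$.

**(H2)** We have $\partial_tg_t=2\eta$, where the $TY$-valued 1-form $\eta$ satisfies $D^*\eta=0$ and $D^*D\eta=-\eta$. Here $D$ is the exterior covariant derivative. Put $\sigma=|\eta|^2+|D\eta|^2$.

**(H3)** In $M_t$ there is an embedded round tube $U_0$ about $\Sigma$ with boundary area $a$ and meridian length at least $L\sqrt a/2$. It satisfies
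$$I:=\int_{M_t-U_0}\sigma\le \frac{C}{aL^4}.$$

**(H4)** The $\epsilon_1$-thick part $\Theta$ of $(Y,g_0)$ lies in the $\epsilon_1/2$-thick part of every $M_t$.

Below, $c$ and $C$ are positive universal constants, independent of $\epsilon_1$ and $a$. We choose $\epsilon_1$ small, then $a$ small, and then $L$ large.

### 2.2. The other tubes

With these choices $U_0$ has radius $\rho_0\ge1$. Its 1-neighbourhood is an embedded tube on which the injectivity radius is much less than $\epsilon_1$. So every point of $\Theta$ is the centre of an embedded ball of radius $\epsilon_1/8$ in $M_t-U_0$. By (H3) and interior elliptic estimates, $\eta$ and its first two derivatives tend to zero on $\Theta$ as $L\to\infty$, uniformly in $Y$ and $t$. Integrating in $t$, we may assume that $g_t$ is as $C^2$-close to $g_0$ on $\Theta$ as we wish.

Let $\epsilon_0=0.1$, which is less than the Margulis constant. Let $V_i$ be the closed $\epsilon_0$-Margulis tube about $\gamma_i$ for $g_0$. The 1-neighbourhood of $\partial V_i$ lies in $\Theta$, so $\partial V_i$ is strictly convex for $g_t$. The universal cover of $(V_i,g_t)$ therefore develops onto a convex subset of $\mathbb H^3$, invariant under a loxodromic. Its axis projects to a closed geodesic which is a core of $V_i$. We still call this geodesic $\gamma_i$, and denote its length by $\ell_i=\ell_i(t)$.

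Fix $t>0$ such that $\ell_i\le2\epsilon_1$ for all $i$. We will prove
$$\sum_i|\dot\ell_i|/\ell_i\le C/L^2. \tag{1}$$

A loxodromic of complex length $\ell+i\theta$ moves a point at distance $\rho$ from its axis by the distance $d$ given by
$$\sinh^2(d/2)=\sinh^2(\ell/2)\cosh^2\rho+\sin^2(\theta/2)\sinh^2\rho. \tag{2}$$
Let $\hat V_i$ be the largest round tube about $\gamma_i$ in $V_i$, and $R_i$ its radius. It touches $\partial V_i$, so the least displacement by a nontrivial deck transformation at radius $R_i$ lies in $[\epsilon_0/2,2\epsilon_0]$. By Dirichlet's theorem, some power of the generator of exponent at most $\ell_i^{-1/2}$ rotates by at most $2\pi\ell_i^{1/2}$. So (2) gives
$$e^{2R_i}\ge c/\ell_i. \tag{3}$$

For $i\ge1$ let $U_i$ be the tube of radius $\rho_i=1$ about $\gamma_i$. For $i\geq0$ let $U_i^+$ be the 1-neighbourhood of $U_i$. Define $\varphi(x)$ to be the infimum, over paths from $U_0$ to $x$, of the length spent outside $\bigcup U_i$. Then $\varphi$ is 1-Lipschitz and takes a constant value $\varphi_i$ on $U_i$, with $\varphi_0=0$. Also
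$$\varphi(x)=\min_{i\ge0}\big(\varphi_i+d(x,U_i)\big).$$

### 2.3. Two weighted estimates

The first estimate is a weighted form of the integration by parts behind Brock and Bromberg's inflexibility theorem [BB].

**Lemma 2.1.** $\displaystyle\sum_{i\ge1}e^{2\varphi_i}\,\ell_i\,(\dot\ell_i/\ell_i)^2\le CI.$

*Proof.* By (H2), the vector field $P$ dual to the 2-form $\eta\wedge *D\eta$ satisfies $\operatorname{div}P=\sigma$. Also $|P|\le|\eta||D\eta|\le\sigma/2$.

Let $w=\min(e^{2\varphi},A)$, where $A>\max_ie^{2\varphi_i}$. The field $(w-1)P$ vanishes on $\partial U_0$. It and its divergence are integrable on $M_t-U_0$, so its divergence integrates to zero. Hence
$$\int_{M_t-U_0}\big(w-\tfrac12|\nabla w|\big)\sigma\le I.$$
The integrand is nonnegative, and on $U_i$ it equals $e^{2\varphi_i}\sigma$.

It remains to show that $\ell_i(\dot\ell_i/\ell_i)^2\le C\int_{U_i}\sigma$. The first variation formula gives $|\dot\ell_i|/\ell_i\le\max_{\gamma_i}|\eta|$. By the interior elliptic estimate, $|\eta(x)|^2$ is at most $C$ times the integral of $\sigma$ over a unit ball about a lift of $x\in\gamma_i$. This ball maps into $U_i$ with multiplicity at most $3/\ell_i$. ∎

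**Lemma 2.2.** $\displaystyle\sum_{i\ge1}e^{-2\varphi_i}/\ell_i\le Ca.$

*Proof.* We construct a subharmonic function comparable to $e^{-2\varphi}$, and bound the mass of its Laplacian from above and below.

Put $\Gamma(\rho)=\log\coth\rho$. As a function of the distance to a geodesic in $\mathbb H^3$, it is harmonic. For $\rho\ge1$ and $s\ge0$ we have $\frac12e^{-2s}\le\Gamma(\rho+s)/\Gamma(\rho)\le e^{-2s}$. Define
$$u_i(x)=e^{-2\varphi_i}\,\frac{\Gamma(\rho_i+d(x,U_i))}{\Gamma(\rho_i)},\qquad u=\max_{i\ge0}u_i .$$
Then $\frac12e^{-2\varphi}\le u\le e^{-2\varphi}$.

Let $x\notin\bigcup U_j$, and take a shortest path from $x$ to the core of $U_i$. Its interior contains no point of cone angle less than $2\pi$. Develop along this path. Near $x$, the distance to the developed core bounds the true distance from above, with equality at $x$. So a harmonic function touches $u_i$ from below at $x$. It follows that each $u_i$, and hence $u$, is subharmonic outside $\bigcup U_j$. Thus $\nu=\Delta u$ is a nonnegative measure there.

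*Upper bound.* Take a cutoff $\chi$ that vanishes near each $U_i$, is radial in each $U_i^+$, equals $1$ elsewhere, and has $|\Delta\chi|\le C$. Cusps contribute no boundary term, because $u$ is bounded and the volume is finite. Therefore
$$\nu\Big(M_t-\bigcup U_i^+\Big)\le\int u\,\Delta\chi\le Ca+C\sum_{i\ge1}e^{-2\varphi_i}\ell_i. \tag{4}$$

*Lower bound.* We claim that for $i\ge1$,
$$\nu(\hat V_i-U_i^+)\ge c\,e^{-2\varphi_i}/\ell_i. \tag{5}$$
Work in the universal cover of $\hat V_i$. Put $v=e^{2\varphi_i+2}u$ and $R=R_i-3$. Since $\varphi$ is 1-Lipschitz, $v\le e^{2\rho}$ at radius $\rho\ge1$.

Every path from $U_0$ to $U_i$ crosses the torus of radius $R$. So some point $y$ at radius $R$ has $\varphi(y)\le\varphi_i-(R-1)$. Thus $v\ge\frac12e^{2R-2}$ on $B(y,1)$.

By (2), the least displacement at $y$ lies in $[c_1,2\epsilon_0]$ for a universal $c_1>0$. Let the deck transformation $g$ realize it. Let $y'$ be the point at distance $\tau$ from $y$ towards the axis, where $\tau$ is a universal constant chosen below. By (3), we may take $\epsilon_1$ so small that the ball $B=B(y',\tau+2)$ projects into $\hat V_i-U_i^+$.

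By (2), $d(y',gy')\le e^{-\tau}$. So the disjoint balls $B(g^ny,c_1/2)$, for $0\le n\le e^\tau$, all lie in $B$. Since $\operatorname{vol}B\le Ce^{2\tau}$, the mean of $v$ over $B$ is at least
$$c\,e^{\tau}\cdot e^{2(R-\tau)},$$
with $c$ independent of $\tau$. On $B(y',1)$, however, $v\le e^2\cdot e^{2(R-\tau)}$. Fix $\tau$ with $ce^\tau\ge2e^2$.

The mean $m(s)$ of $v$ over the sphere of radius $s$ about $y'$ is nondecreasing, with $m'(s)=\Delta v(B(y',s))/(4\pi\sinh^2s)$. Hence
$$\Delta v(B)\ge m(\tau+2)-m(1)\ge e^{2(R-\tau)}.$$
By (2), the least displacement is bounded below on $B$, so $B$ projects with bounded multiplicity. Now (3) gives (5).

Sum (5) over $i$ and compare with (4). Since $\ell_i\le2\epsilon_1$ is small, the last term of (4) can be absorbed. ∎

The two lemmas, Cauchy–Schwarz and (H3) give $\sum|\dot\ell_i|/\ell_i\le C\sqrt{aI}\le C/L^2$. This is (1). For large $L$, continuity now shows that $\ell_i\le2\epsilon_1$ for all $i$ and $t$. Integrating (1) gives the inequality of Theorem D.

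Finally, a closed geodesic of $Y(r)$ shorter than $\epsilon_1/2$ misses $\Theta$, by (H4). It cannot lie in a cusp neighbourhood. So it is homotopic to a power of $\Sigma$ or of some $\gamma_i$, and lies in the geodesic link. This proves Theorem D. ∎

## 3. A lemma on finite groups

From now on, "bounded" means bounded by a universal constant.

Call a finite group *small* if it has a 2-generator abelian normal subgroup with cyclic quotient. Small groups are metabelian and 3-generated. Their subgroups and quotients are small.

Let a finite group act on a finite set $\Omega$ with small point stabilizers, and fix $o\in\Omega$. A *star of size $m$* consists of group elements $h_1,\dots,h_m$ and disjoint sets $P_1,\dots,P_m\subset\Omega-\{o\}$ such that:

- $h_i$ moves $o$ and preserves $P_i\cup\{o\}$;
- $h_i$ preserves $P_k$ for all $k\ne i$.

**Lemma 3.1.** *The size of a star is bounded.*

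*Proof.* Let $H=\langle h_1,\dots,h_m\rangle$. We use three ways of passing to a smaller star.

**(a)** *The derived group $H'$ contains a star of size $\lfloor m/2\rfloor$.*

We have $h_1h_2o\in P_2$ and $h_2h_1o\in P_1$, so $h_1^{-1}h_2^{-1}h_1h_2$ moves $o$. Use this element with the set $P_1\cup P_2$, and treat the other pairs likewise. In particular, if $H$ has derived length at most $d$, then $m<2^d$.

**(b)** *For any prime $p$, one half of the star generates a group with small Sylow $p$-subgroups.*

Let $P$ be the union of the sets in the first half. The first half preserves $P\cup\{o\}$, and the second preserves $P$. One of these two sets has cardinality prime to $p$, so the corresponding Sylow subgroup fixes a point.

**(c)** *Suppose $R\triangleleft H$ and $H/R$ is not metabelian. Then for some $i$, the group $H_i=\langle h_k:k\ne i\rangle$ does not map onto $H/R$, and all Sylow subgroups of $H_i\cap R$ are small.*

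If $R$ were transitive on $Ho$, then $H/R$ would be a quotient of the stabilizer of $o$. So $h_io\notin Ro$ for some $i$. The element $h_i$ maps $(P_i\cup\{o\})\cap Ro$ onto $P_i\cap Rh_io$. Hence
$$|P_i\cap Rh_io|=|P_i\cap Ro|+1.$$
As $H_i$ preserves $P_i$, it cannot map $Ro$ to $Rh_io$, so $H_iR\ne H$. Also $H_i\cap R$ preserves two sets of consecutive cardinalities, so each of its Sylow subgroups fixes a point.

*The solvable case.* Suppose $H$ is solvable and $m\ge4$. By (a), $H''\neq1$, so (c) applies to $R=H'''$. The solvable group $W=H_i\cap R$ then has small Sylow subgroups, so its Fitting subgroup $F$ is metabelian.

Since $F$ is the intersection of the centralizers of the chief factors, $W/F$ embeds in a product of solvable linear groups of degree at most three. These have bounded derived length, by Zassenhaus's theorem. As $H_i'''\le W$, the group $H_i$ has bounded derived length. By (a), $m$ is bounded.

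*The general case.* By (b), we may assume that $H$ has small Sylow 2-subgroups. Every nonabelian simple group contains $(\mathbb Z/2)^2$, and $(\mathbb Z/2)^4$ is not small. So for each nonsolvable $G\le H$, the quotient of $G$ by its solvable radical has a simple socle $S(G)$, and embeds in $\operatorname{Aut}S(G)$.

We use two consequences of the classification. Outer automorphism groups of simple groups are solvable of bounded derived length. A simple group with small Sylow 2-subgroups embeds in $GL_d(k)$, with $k$ a finite field and $d$ bounded.

Assume $H$ is nonsolvable, embed $S(H)$ in this way, and let $p=\operatorname{char}k$. By (b), we pass to a star generating a group with small Sylow $p$-subgroups. Let $G$ be any nonsolvable subgroup of that group. Then $S(G)$ is a composition factor of a subgroup of $GL_d(k)$. By Larsen and Pink [LP, Theorem 0.2], such a factor has bounded order or is of Lie type in characteristic $p$. In the latter case its Sylow $p$-subgroup is small, which bounds both its Lie rank and the degree of its field over $\mathbb F_p$. Hence $S(G)$ lies in a list of bounded length.

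Now take a star generating such a $G$. Applying (a) a bounded number of times gives a star whose image in $\operatorname{Aut}S(G)$ lies in $S(G)$. If it generates $S(G)$, apply (c) to make the image proper. The resulting star generates a group that is solvable or has a strictly smaller simple factor. After boundedly many repetitions we reach the solvable case, and the size has dropped only by a bounded factor. ∎

## 4. Common fillings of hyperbolic manifolds

**Proposition 4.1.** *Let $Z,Z'$ be oriented hyperbolic manifolds with chosen cusps $o,o'$. Let $s,s'$ be sets of slopes on the other cusps, at most one on each. Let $r_j$ be distinct slopes on $o$, and $r'_j$ slopes on $o'$. Suppose that $g_j:Z\to Z'$ are orientation-preserving homeomorphisms with*
$$g_j(s\cup\{r_j\})=s'\cup\{r'_j\}.$$
*Then $g_j(o)=o'$ for all but boundedly many $j$.*

*Proof.* By Mostow–Prasad rigidity we may identify $Z'$ with $Z$ and take the $g_j$ in the finite group $G=\operatorname{Isom}^+(Z)$. The stabilizer of a cusp acts faithfully by orientation-preserving isometries on a flat torus. So it is small, and its orbits on the slopes of that cusp have size at most three.

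Call the $G$-orbit $[r]$ of a slope its *colour*. Consider the indices with $g_jo\ne o'$. Keeping at least a third of them, we may assume that the $[r_j]$ are distinct. We may also assume that at least two indices remain.

In the free abelian group on colours, $[r_j]-[r'_j]$ is independent of $j$. Since $[r_j]$ varies, this difference is zero. Let $A_j$ and $A'_j$ be the sets of cusps carrying a slope of colour $[r_j]$ in $s$ and $s'$ respectively. Then
$$g_j(A_j\cup\{o\})=A'_j\cup\{o'\},\qquad g_j(A_k)=A'_k\quad(k\ne j).$$
In particular $g_jo\in A'_j$, so the cusps $g_jo$ are distinct. Therefore the elements $h_i=g_{2i}^{-1}g_{2i-1}$ and the sets $P_i=A_{2i-1}\cup A_{2i}$ form a star. Apply Lemma 3.1. ∎

**Proof of Theorem C.** At the cost of doubling $N'$, assume that all $f_j$ preserve orientation. Let $n$ exceed the bound in Proposition 4.1. Choose $L\ge L_1$ with $2nC/L^2<1$ and $C/L^2<\epsilon_1/10$, where the constants are those of Theorem D.

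Slopes of normalized length below $L$ have pairwise distance at most $L^2$, so there are boundedly many of them. If the theorem fails, we therefore find $n$ maps $f_j$ that violate its conclusion, with all $r_j$ and $r_j'$ of normalized length at least $L$.

For each $j$ and each geodesic $\gamma\subset Y$ shorter than $\epsilon_1$, take the closed interval between $\log\ell_Y(\gamma)$ and $\log\ell_{Y(r_j)}(\gamma)$. Do the same for $Y'$. By Theorem D these intervals have total length less than one. Choose $\epsilon\in(\epsilon_1/10,\epsilon_1/2)$ with $\log\epsilon$ in none of them.

Let $\Lambda\subset Y$ and $\Lambda'\subset Y'$ be the links of geodesics shorter than $\epsilon$. Their complements are hyperbolic, as are all complements of geodesic links. For every $j$, the link of geodesics shorter than $\epsilon$ in $Y(r_j)$ is isotopic to the union of $\Lambda$ and the core. The same holds for $Y'(r_j')$.

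Each $f_j$ is isotopic to an isometry, by Mostow–Prasad rigidity and [Wa, GMT]. So it induces $g_j:Y-\Lambda\to Y'-\Lambda'$ as in Proposition 4.1, where $s$ and $s'$ are the meridians of $\Lambda$ and $\Lambda'$. Some $g_j$ then takes $o$ to $o'$, a contradiction. ∎

**Corollary 4.2.** *Only boundedly many slopes on one cusp of a hyperbolic manifold give the same oriented manifold.*

*Proof.* Choose one such slope from each orbit of the orientation-preserving cusp stabilizer. The orbits have size at most three. Apply Theorem C to the chosen slopes and a cyclic permutation of them. ∎

## 5. Proof of Theorem A

Homeomorphisms in this section preserve orientation. We use the following standard facts.

- Each JSJ piece of a knot exterior is hyperbolic, a torus knot exterior, a cable space or a composing space. Each JSJ torus separates a pattern space from a nontrivial knot exterior [Bu].
- A homeomorphism of nontrivial knot exteriors takes $(\mu,\lambda)$ to $\pm(\mu,\lambda)$, so the knots are equal [GL].
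- If $B$ is a pattern space of winding number $w$, then $H_1(B(p/q))=\mathbb Z\oplus\mathbb Z/\gcd(p,w)$. If $w\neq0$, the rational longitude of $B(r)$ is $r/w^2$ [Go].
- If $K$ is the $(a,t)$-cable of $J$, with winding number $t$, and $\Delta(r,at)=1$, then $K(r)=J(r/t^2)$ [Go]. When $J$ is nontrivial we call such a slope *collapsing*. The slopes $r$ and $r/t^2$ then have the same numerator.

"Many" will mean more than a suitable universal constant. Suppose that $K$ and $K'$ share many slopes $r_j\ne0$. Suppose also that no $r_j$ has the form $1/n$, or that $K$ has no companion torus of winding number zero. We must show $K=K'$. We may discard boundedly many slopes, or pass to a fixed fraction of them, but only a bounded number of times.

### 5.1. Rooted trees

Every surgery determines the unknot [KMOS], so assume both knots are nontrivial.

We may assume that all $r_j$ are collapsing for $K$, or that none is. In the first case define $J$ and $t$ as above. In the second put $J=K$ and $t=1$. Let $X$ be the exterior of $J$, let $Y$ be the JSJ piece containing $\partial X$, and put $\rho_j=r_j/t^2$. Make the same definitions for $K'$. We have homeomorphisms
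$$f_j:X(\rho_j)\to X'(\rho'_j).$$

Two distinct slopes have at most two common neighbours at distance one. So when $t>1$ we may assume that no $r_j$ is an integer. If moreover $J$ is a cable or torus knot, we may assume that no $\rho_j$ is at distance one from its fibre slope. We do the same for $K'$. Finally, we assume that all $r_j$ are integers or none is.

It suffices to prove $J=J'$ and $t=t'$. Indeed, if $t>1$, then three common collapsing slopes force $a=a'$.

After discarding boundedly many slopes, the JSJ decomposition of $X(\rho_j)$ is obtained from that of $X$ by replacing $Y$ with $Y(\rho_j)$ (compare [So, §3]). There are four cases.

- If $Y$ is hyperbolic, so is $Y(\rho_j)$.
- If $Y$ is a torus knot exterior, then $Y(\rho_j)$ is a closed Seifert manifold.
- If $Y$ is a cable space, then $Y(\rho_j)$ fibres over a disc with two cone points. It has a second fibration only if it is the twisted $I$-bundle over the Klein bottle. The second fibre is then its rational longitude, which matches the adjacent fibre for at most one $j$. We always use the fibration over the disc.
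- If $Y$ is a composing space, its fibration by meridians extends, with a cone point whose order is the denominator of $\rho_j$. This fibration is unique unless $J$ has two prime summands and $\rho_j\in\mathbb Z$. Then $Y(\rho_j)=T^2\times I$, which we regard as a single torus. It is a JSJ torus except for at most one $j$.

Form the tree whose vertices are the JSJ pieces and the JSJ tori of $X(\rho_j)$, with edges given by incidence. It is independent of $j$. Its *root* is the vertex $Y(\rho_j)$. Each $f_j$ induces an isomorphism from this tree to the tree for $X'$.

**Lemma 5.1.** *If many $f_j$ take root to root, then $K=K'$.*

*Proof.* The list above shows that $Y$ and $Y'$ have the same type.

*Hyperbolic.* By Theorem C, some $f_j$ restricts after isotopy to a homeomorphism $X\to X'$ taking $\rho_j$ to $\rho_j'$. So $J=J'$ and $t=t'$.

*Composing space.* The map $f_j$ matches the exteriors of the prime summands, preserving or reversing all their meridians simultaneously. So $J=J'$. The order of the cone point gives $t=t'$.

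*Cable space.* The map $f_j$ matches the companion exteriors, so it preserves slope coordinates on their boundaries. The fibre slopes give $J=J'$. The rational longitudes of the roots then give $t=t'$.

*Torus knot.* Write $J=T_{a,b}$ and $J'=T_{c,d}$, and put $n=t^2ab$ and $n'=t'^2cd$. For $r_j=p/q$, the orders of the cone points are $|a|,|b|,|p-qn|$ and $|c|,|d|,|p-qn'|$. So either $|p-qn|=|p-qn'|$, or
$$|p-qn|\in\{|c|,|d|\}\quad\text{and}\quad|p-qn'|\in\{|a|,|b|\}.$$
If $n\ne n'$, this leaves boundedly many slopes. Hence $n=n'$.

If $|p-qn|>1$ for some $j$, then $\{|a|,|b|\}=\{|c|,|d|\}$, and we are done. Otherwise $t=t'=1$ by our assumptions, so $ab=cd$. Knots that share a nonzero slope have the same value of $\Delta''(1)$, where $\Delta$ is the Alexander polynomial [BL]. Thus $(a^2-1)(b^2-1)=(c^2-1)(d^2-1)$, and $J=J'$. ∎

We may now assume that the trees have more than one vertex.

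**Lemma 5.2.** *The vertices of both trees can be labelled, for each $j$, so that:*

1. *$f_j$ preserves labels;*
2. *the labels of non-root vertices are independent of $j$;*
3. *each root has any given label for only boundedly many $j$.*

*Proof.* It suffices to check (3) for one root. Comparing the multisets of all labels then gives it for the other.

*Case 1: $Y$ or $Y'$ is hyperbolic.* Label each hyperbolic piece by its oriented homeomorphism type, and label other vertices trivially. Apply Corollary 4.2.

For the other cases, note that a piece defines a quadratic form $Q$ on $H_1(T;\mathbb R)$ for each of its boundary tori $T$. For a hyperbolic piece, $Q$ is the square of normalized length. For a Seifert piece with fibre $h$, it is $Q(x)=(x\cdot h)^2$. The forms defined by a Seifert root do not depend on $j$.

*Case 2: neither is hyperbolic, and some root is a torus.* Label each torus by $\det(Q_1+Q_2)$, using the forms from its two sides and an integral basis. Label pieces trivially. At a root torus, changing the integer $\rho_j$ changes the gluing by twists along $\mu$. The label is thus a quadratic polynomial in $\rho_j$, with leading coefficient $Q_1(\mu)Q_2(\mu)>0$.

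*Case 3: both roots are Seifert pieces.* We use a relative Euler number, as in [LW]. Let $Z$ be a Seifert piece with fibre $h$. On each of its boundary tori, let $d$ be the real class with $d\cdot h=1$ that minimizes the form $Q$ of the neighbouring piece. It is unique because $Q(h)>0$. Then $\sum d=e\,h$ in $H_1(Z;\mathbb R)$ for a unique real $e$. Label $Z$ by $e$, and label other vertices trivially.

At the root, $\sum d+\rho_j/(\rho_j\cdot h)=e\,h$ in $H_1(Y;\mathbb R)$, where $\rho_j$ is viewed as a class on $\partial X$. So $e$ determines $\rho_j$. ∎

The lemma has the following consequence.

**(∗)** If many $f_j$ map a fixed set of vertices onto a fixed set of vertices, then one set contains its root if and only if the other does.

### 5.2. Matching the branches that contain the roots

Let $Z$ be a non-root vertex. The *branches* at $Z$ are the closures of the components of $X(\rho_j)-Z$. The branch towards the root is a filled pattern space $B(\rho_j)$. Denote its winding number by $w_Z$, and the complementary knot exterior by $E_Z$. Every other branch is a knot exterior independent of $j$.

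Suppose that $f_j(Z)=Z'$ for all $j$, where $Z'$ is also a non-root vertex. Call $f_j$ *good* if $f_j(B(\rho_j))=B'(\rho'_j)$.

**Lemma 5.3.** *Assume $w_Z\ne0$.*

1. *If $Z$ is not a composing space, all but boundedly many $f_j$ are good.*
2. *If $Z$ is a composing space and all $f_j$ respect fixed orientations of the fibres, then every $f_j$ can be made good. This changes $f_j$ only on $Z\cup B(\rho_j)\cup f_j^{-1}(B'(\rho_j'))$.*

*Proof.* (1) If $Z$ is hyperbolic, mark each boundary torus of $Z$ and $Z'$ with the rational longitude of its branch. The slopes $\rho_j/w_Z^2$ are distinct, so Proposition 4.1 applies.

Otherwise $Z$ has at most two branches. All the $f_j$ that are not good take the branch containing the root to the same branch not containing the root. Apply (∗).

(2) Record each branch by its oriented homeomorphism type, together with the oriented fibre of $Z$ on its boundary. The formal difference $[B(\rho_j)]-[B'(\rho_j')]$ is independent of $j$. By the construction of the labels, $[B(\rho_j)]$ determines the multiset of labels in that branch. So $[B(\rho_j)]$ is not constant, and the difference is zero.

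If $f_j$ is not good, there is therefore a homeomorphism $\psi$ from $B(\rho_j)$ to the different branch $f_j^{-1}(B'(\rho'_j))$ that preserves the oriented fibre. Exchange these two branches by $\psi$ and $\psi^{-1}$.

This exchange extends over $Z$, fixing its other boundary tori. To see this, start with a half twist of the planar base. The remaining discrepancies on the two tori are opposite twists along the fibre. They are corrected by twisting along a vertical annulus joining the tori. Precompose $f_j$ with the resulting homeomorphism. ∎

### 5.3. Descent to the roots

The leaves of each tree are pieces, so each tree has a central vertex. Every $f_j$ takes centre to centre. We walk from the centres towards the roots, maintaining vertices $Z,Z'$ with $f_j(Z)=Z'$ for all $j$. By (∗), the two walks reach their roots simultaneously, and Lemma 5.1 then finishes the proof. We can take a step whenever all $f_j$ are good.

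**While $w_Z=0$.** In this case our hypothesis says that no $\rho_j$ has numerator $\pm1$. So $H_1(B(\rho_j))\neq\mathbb Z$, and $B(\rho_j)$ is not a knot exterior. Every $f_j$ is therefore good.

**The first vertex with $w_Z\ne0$.** By Lemma 5.3, we may pass to a fixed fraction of the slopes and assume that all $f_j$ are good. Their restrictions $E_Z\to E_{Z'}$ agree up to sign on the homology of the boundary. Keep at least half of them, with the same sign. Their boundary maps are then isotopic, so we may redefine the $f_j$ to agree on $E_Z$.

**Later vertices.** These all have $w_Z\neq0$. There may be arbitrarily many, so we must lose no more slopes. We show by induction that all $f_j$ can be made to agree on $E_Z$ and map it to $E_{Z'}$.

At a torus vertex there is nothing to do. Let $Z$ be a piece, entered through the torus $T_+$. By induction all $f_j$ agree on the knot exterior $E_+$ bounded by $T_+$. Put $T=\partial E_Z$ and $W=\overline{E_Z-E_+}$. Then $W$ is a pattern space of nonzero winding number. So restriction gives isomorphisms
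$$H^1(T;\mathbb Q)\cong H^1(W;\mathbb Q)\cong H^1(T_+;\mathbb Q). \tag{6}$$

Suppose $Z$ is Seifert fibred. If it is a cable space, every $f_j$ is good. If it is a composing space, Lemma 5.3(2) makes every $f_j$ good without changing it on $E_+$. By (6), the maps $f_j|_T$ agree on homology. So we may make them agree on $E_Z$.

Suppose $Z$ is hyperbolic. By Lemma 5.3(1), at least one of the maps is good. Use it to identify $E_{Z'}$ with $E_Z$. Each $f=f_j$ now preserves $Z$ and is the identity on $E_+$.

Let $m\ge1$ be least with $f^m(T)=T$. The intermediate images of $B(\rho_j)$ are branches contained in $W$. So $f^m$ defines a homeomorphism
$$B(\rho_j)\to B'(\rho_j').$$
We claim that it is isotopic to the identity on $T$.

Let $\alpha$ generate $H^1(W\cup B(\rho_j);\mathbb Q)$. It is nonzero on $T_+$, and hence on $T$ by (6). The classes $\alpha$ and $(f^{-1})^*\alpha$ agree on $T_+$, and hence on $W$. So $f|_Z$ preserves $\alpha|_Z$, and $f^m$ fixes the nonzero class $\alpha|_T$.

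By Mostow–Prasad rigidity, $f^m$ acts on $H^1(T)$ with finite order. An element of finite order in $SL_2(\mathbb Z)$ that fixes a nonzero vector is the identity. This proves the claim.

Replace $f_j$ by the map equal to $f^m$ on $B(\rho_j)$ and to the identity on $E_Z$. No slope is lost. This completes the induction and proves Theorem A. ∎

## 6. Proof of Theorem B

Satellite constructions of knots with one common surgery go back to Brakes [Bra]. We build a pattern in stages, each of which creates a symmetry for one more slope.

To *splice* two link exteriors is to glue them along boundary tori, exchanging meridians and longitudes. A knot exterior is *invertible* if it has an orientation-preserving self-homeomorphism acting by $-1$ on the homology of its boundary. For an orientation-preserving symmetry of a link that preserves each component, let $\varepsilon_c=\pm1$ record its effect on the orientation of the component $c$.

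**Two links.** Let $k\cup v\cup u$ be the closure of the pure 3-braid $[A_{13},[A_{13},A_{23}]]$, with strands in that order. Every proper sublink is trivial. The component $u$ represents $[x,[x,y]]$ in the free group on the meridians $x,y$ of $k,v$. So the link is nonsplit. The action of a symmetry on the third lower central quotient of this free group gives
$$\varepsilon_u=\varepsilon_k^2\,\varepsilon_v=\varepsilon_v. \tag{7}$$
Let $D$ be the exterior of this link.

Let $a\cup b\cup o$ be the Borromean rings, with hyperbolic exterior $\mathcal B$. The triple linking number gives
$$\varepsilon_a\varepsilon_b\varepsilon_o=1. \tag{8}$$
The standard rotational symmetries of the rings realize
$$(a,b,o)\mapsto(-a,b,-o)\qquad\text{and}\qquad(a,b,o)\mapsto(b,a,-o). \tag{9}$$

**The construction.** There are infinitely many noninvertible hyperbolic knots, for example Trotter's pretzel knots [Tr]. Choose one, $J_0$, whose exterior is not a JSJ piece of $D$. Splice its exterior to $D$ along $v$, and call the result $B_1$. Call the torus of $u$ its *free* boundary.

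Let the given slopes be $1/n_1,\dots,1/n_m$. We construct $B_1\subset B_2\subset\dots\subset B_{m+1}$, each bounded by the torus of $k$ and one free torus. Filling always refers to $k$. Each $B_i$ has the following property.

**(P)** For every $n\in\mathbb Z$, the manifold $B_i(1/n)$ is a knot exterior, with the given meridian and longitude on the free torus. For $n=0$ the knot is trivial.

For $B_1$ this holds because $k\cup v$ and $v\cup u$ are trivial links and all linking numbers vanish.

Given $B_i$, put $C_i=B_i(1/n_i)$. If $C_i$ is invertible, let $B_{i+1}=B_i$. Otherwise form $B_{i+1}$ from a copy of $\mathcal B$ by splicing the free torus of $B_i$ to $a$, and a copy of $C_i$ to $b$. The new free torus is that of $o$. Property (P) persists because the Borromean rings are Brunnian.

If $B_i(1/n)$ is invertible, then so is $B_{i+1}(1/n)$, by the first symmetry in (9). Also $B_{i+1}(1/n_i)$ is invertible. Either it equals the invertible $C_i$, or it has copies of $C_i$ at both $a$ and $b$, and the second symmetry in (9) applies. So $B=B_{m+1}$ has $B(1/n_i)$ invertible for every $i$.

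Choose a noninvertible hyperbolic knot $J_1$ whose exterior is not a JSJ piece of $B$. Splice its exterior to the free torus of $B$ in the two ways that differ by $-1$. Call the results $X_+$ and $X_-$. By (P) with $n=0$, they are exteriors of knots $K_\pm\subset S^3$, with the meridian and longitude of $k$. Since $B(1/n_i)$ is invertible, $K_+$ and $K_-$ share $1/n_i$ for every $i$.

**The knots are distinct.** An isotopy from $K_+$ to $K_-$ would give an orientation-preserving homeomorphism $F:X_+\to X_-$ that preserves the meridian of $k$. All splicing tori are JSJ tori, so we may assume that $F$ respects the JSJ decompositions.

The exterior of $J_1$ occurs only once as a piece. So $F$ preserves it, and preserves each piece on the path from it to the boundary. Hence $F$ preserves $B_1$, each copy of $\mathcal B$ on that path, and each attached $C_i$. Inside $B_1$ it preserves the exterior of $J_0$, and so also $D$.

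On each of the splicing tori between these parts, $F$ acts by $\pm1$. Indeed, it acts with finite order and preserves the longitude of an adjacent hyperbolic piece. So on $D$ and on these copies of $\mathcal B$, it extends to a symmetry of the link.

Since $J_0$ is noninvertible, $\varepsilon_v=1$. By (7), $\varepsilon_u=1$. Each attached $C_i$ is noninvertible, so $\varepsilon_b=1$ on each copy of $\mathcal B$ along the path, and (8) gives $\varepsilon_o=\varepsilon_a$. Thus $F$ acts by $+1$ on the free torus of $B$. The two gluings differ by $-1$, so $F$ inverts $J_1$, a contradiction. ∎
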